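# Sharp noise stability of the random assignment problem with an interpolated cavity field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal assignments are often computed from costs that are known only approximately, so one wants to know how much of the solution survives a perturbation. For the random assignment problem the optimum is known to be stable in a qualitative sense, but the available arguments give no rate. We determine the rate, in the limit of large problem size, for every perturbation that acts independently on the entries and satisfies a mild tail condition. Up to absolute constants, the expected fraction of reassigned rows is the root of one scalar equation. In the two basic cases we also find the constant. Resampling a small fraction $\varepsilon$ of the costs reassigns a fraction asymptotic to $\pi\sqrt{3\varepsilon/8}$ of the rows. Relative errors of small size $s$ in all the costs reassign a fraction asymptotic to a constant times $s^{2/3}$, where the constant is given by a boundary value problem. The proof joins the cavity fields of the two problems by a piecewise linear path and derives an exact identity along that path.

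## 1 Introduction

The assignment problem is a basic model of allocation. Given an $n\times n$ matrix of costs $C_{ij}$, one looks for the permutation $M$ that minimizes $\sum_i C_{i,M(i)}$. With independent random costs it has become a standard test case for the probabilistic study of optimization. Mézard and Parisi (1985) predicted that the optimal cost tends to $\pi^2/6$, and Aldous (2001) proved it. Exact formulas for exponential costs were obtained by Linusson and Wästlund (2004) and Nair et al. (2005), and a central limit theorem by Mordant (2026).

Less is known about how the optimal permutation depends on the data. Let $\tilde C$ be a noisy version of $C$, with optimal permutation $\tilde M$. We study the limiting expected fraction of reassigned rows,

$$
\delta=\lim_{n\to\infty}\frac1n\,E\,\#\{i: M(i)\ne\tilde M(i)\}. \tag{1}
$$

Finding the order of such a quantity for small noise is the basic question in the theory of noise sensitivity (Benjamini et al., 1999) and of chaos in disordered systems (Chatterjee, 2014). For weighted majority functions, resampling a fraction $\varepsilon$ of the input changes the output with probability $O(\sqrt\varepsilon)$ (Peres, 2004). Israeli and Peled (2024) found the noise threshold for the geometry of the minimum spanning tree. Chatterjee and Ray (2024) developed a general qualitative notion of stability for random optimization problems.

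For the assignment problem, Aldous (2001) showed that every nearly optimal permutation agrees with the optimum on most rows. Bandyopadhyay (2011) and Salez and Shah (2009) showed that the limiting optimal matching is a function of the limiting costs. These results express stability, but they are qualitative. We are not aware of a proved rate for (1) beyond the trivial bound $\delta\ge\varepsilon$ for resampling.

Quantitative predictions come from statistical physics. Houdayer and Martin (1998) observed long alternating cycles of very small cost in random matching problems. Aldous and Percus (2003) and Pagnani et al. (2003) argued nonrigorously that changing a fraction $\delta$ of the optimal matching costs order $\delta^3$. Both findings suggest that a small perturbation is strongly amplified.

Here we determine the amplification. We associate with the noise a function $\theta$ on the real line, which records how often a very cheap entry is moved by a given factor. We then prove that $\delta$ is bounded above and below by absolute constants times the positive root $\sigma$ of

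$$
2\sigma^3=\int_{-\sigma}^{\sigma}\theta(v)\,dv. \tag{2}
$$

If each cost is resampled with probability $\varepsilon$, we obtain the sharper statement $\delta\sim\pi\sqrt{3\varepsilon/8}$. If each cost has an independent relative error of variance $s^2$, we obtain $\delta\sim\gamma(\pi s)^{2/3}$ with a universal constant $\gamma$.

The second exponent is the one suggested by balancing the predicted cost $\delta^3$ against the noise variance. The same heuristic would suggest $\varepsilon^{1/3}$ for resampling, and that is not the true order.

The difficulty is that the recursion describing the optimum has a neutral direction, because dual variables can be shifted by a constant. A perturbation is therefore not contracted to first order. We use this shift as the parameter of a piecewise linear path from one solution to the other. At each point of the path the first order terms cancel exactly, leaving an identity between a quadratic term and the noise.

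Section 2 sets up the interpolation and gives the general rate. Section 3 derives the sharp constants and a consequence for low degree approximation. Section 4 describes what remains open. All proofs are in the Appendix.

## 2 An Interpolated Cavity Field for a Pair of Assignment Problems

We write $a_+=\max(a,0)$ and $a\wedge b=\min(a,b)$. For the logistic distribution we use

$$
F(x)=\frac1{1+e^{-x}},\qquad \bar F=1-F,\qquad f=F\bar F,\qquad \Lambda(x)=\log(1+e^x).
$$

If $X$ is logistic, then $E(x+X)_+=\Lambda(x)=-\log\bar F(x)$. Also $\int f^2=1/6$. If $S$ is the sum of two independent logistic variables, then $ES_+=1$ and $ES_+^2=\pi^2/3$. Integrals without limits are over $\mathbb R$, and $c_1,c_2,\dots$ are positive absolute constants.

### 2.1 The Noise Profile

The pairs $(C_{ij},\tilde C_{ij})$ are independent copies of a pair $(C,\tilde C)$ of positive random variables whose law does not depend on $n$. We impose the following *tail condition*. Both marginal distributions are continuous, $P(C\le x)\sim x$ and $P(\tilde C\le x)\sim x$ as $x\downarrow0$, and the limit

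$$
K(a,b)=\lim_{x\downarrow0}\frac{P(C\le ax,\ \tilde C\le bx)}{x}
$$

exists for all $a,b>0$. Multiplying a matrix by a constant does not change its optimal permutation, so any positive finite slopes at zero can be normalized to one. The pair need not be exchangeable.

The function $K$ is homogeneous of degree one. It is nondecreasing and 1-Lipschitz in each argument. We set $K(a,b)=0$ when $a\wedge b\le0$.

Define the *noise profile*

$$
\theta(v)=1-\frac{K(1,e^v)}{1\wedge e^v},\qquad v\in\mathbb R .
$$

For $v\ge0$, it is the limit of $P(\tilde C>e^vx\mid C\le x)$ as $x\downarrow0$. For $v\le0$, it is the limit of $P(C>e^{|v|}x\mid\tilde C\le x)$. Thus $\theta$ takes values in $[0,1]$, increases on $(-\infty,0]$ and decreases on $[0,\infty)$, in the weak sense. We call such a function unimodal.

We assume that $\theta_0:=\theta(0)$ is positive, since otherwise the noise vanishes in the limit. The average of $\theta$ over $[-\sigma,\sigma]$ is nonincreasing in $\sigma$, so (2) has a unique positive root $\sigma$.

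The noise enters our formulas through

$$
R(a,b)=(a\wedge b)_+-K(a,b).
$$

By homogeneity, $R(a,b)=(a\wedge b)\,\theta(\log(b/a))$ for $a,b>0$. Otherwise $R(a,b)=0$.

**Lemma 1.**

(i) We have $\sigma\le1$ and $\sigma^2\le\theta_0\le3\sigma^{3/2}$.

(ii) Let $A\ge1$ and $z\in\mathbb R$. Let $I$ be an interval of length $\sigma$, and let $a(t)\le A$ be measurable on $I$. Then

$$
\int_I R\big(a(t),\,a(t)+z+t\big)\,dt\le4A^2\sigma^3 .
$$

### 2.2 Optimality Conditions

The Poisson weighted infinite tree (PWIT) is the rooted tree in which the edges from each vertex to its children carry the points $\xi_1,\xi_2,\dots$ of an independent rate one Poisson process on $(0,\infty)$. We use two known results about it.

**(F1)** There is a measurable function $\Phi$ of a weighted tree with the following property. Let $X_v$ be the value of $\Phi$ on the subtree of the PWIT below $v$. Then $X_v$ is logistic, and almost surely $X_v=\min_i(\xi_i-X_{vi})$, where the minimum is over the children $vi$ of $v$. These *cavity fields* were constructed by Aldous (2001), and Bandyopadhyay (2011) proved that they are functions of the weights.

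**(F2)** Suppose that the costs are independent copies of a bounded, continuously distributed variable $C>0$ with $P(C\le x)\sim x$. Take the complete bipartite graph with weights $nC_{ij}$, rooted at row 1 and marked with the optimal assignment. It converges locally in distribution to the PWIT marked with a perfect matching, in which the root is matched to the child that attains the minimum in (F1). This is due to Aldous (2001); see also Salez and Shah (2009, Theorem 6.1).

Under the tail condition, $nP\{(nC,n\tilde C)\in\cdot\}$ converges vaguely on $[0,\infty]^2\setminus\{(\infty,\infty)\}$ to a measure $\nu$. Both marginals of $\nu$ are Lebesgue measure on $[0,\infty)$, and $\nu([0,a]\times[0,b])=K(a,b)$.

**Proposition 1.** There is a pair $(X,\tilde X)$ with logistic marginals that has the following two properties.

I. If $(\xi_i,\tilde\xi_i)$ are the points of a Poisson process with intensity $\nu$, and $(X_i,\tilde X_i)$ are independent copies of $(X,\tilde X)$, independent of that process, then

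$$
(X,\tilde X)\overset d=\Big(\min_i(\xi_i-X_i),\ \min_i(\tilde\xi_i-\tilde X_i)\Big). \tag{3}
$$

II. The limit (1) exists. With $S=X_1+X_2$ and $\tilde S=\tilde X_1+\tilde X_2$,

$$
\delta=1-EK(S,\tilde S)=E(S_+-\tilde S_+)_++ER(S,\tilde S). \tag{4}
$$

### 2.3 The Interpolation and a Balance Identity

By (4), we need to understand the displacement $Z=\tilde X-X$. It has mean zero. Consider the path

$$
Y_t=\min\big(X+t/2,\ \tilde X-t/2\big),\qquad t\in\mathbb R .
$$

It is piecewise linear with one breakpoint, at $t=Z$. To the left of the breakpoint it is a shift of the original field, and to the right it is a shift of the perturbed field. Define

$$
\begin{aligned}
g_t(x)&=P(Y_t>x)=P(X>x-t/2,\ \tilde X>x+t/2),\\
q_t(x)&=P(X\le x-t/2,\ \tilde X>x+t/2)=\bar F(x+t/2)-g_t(x),\\
p_t(x)&=P(\tilde X\le x-t/2,\ X>x+t/2)=\bar F(x+t/2)-g_{-t}(x).
\end{aligned}
$$

These functions determine the law of the breakpoint, because

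$$
\int q_t=E(Z-t)_+,\qquad \int p_t=E(-Z-t)_+ . \tag{5}
$$

The effect of the noise at position $t$ is measured by

$$
r_t(x)=E\,R\big(x-t/2+X,\ x+t/2+\tilde X\big),\qquad J(t)=E\,r_t(Y_t).
$$

**Proposition 2.** For all $t$ and $x$ we have $0\le r_t(x)\le\theta_0\Lambda(x)$ and

$$
\begin{aligned}
q_t(x)&=\bar F(x+t/2)\Big[1-\exp\Big(-\int_{-x}^\infty p_t-r_t(x)\Big)\Big],\\
p_t(x)&=\bar F(x+t/2)\Big[1-\exp\Big(-\int_{-x}^\infty q_t-r_{-t}(x)\Big)\Big].
\end{aligned} \tag{6}
$$

Moreover, for every $t$,

$$
\int q_t(x)\,q_{-t}(-x)\,dx+\int p_t(x)\,p_{-t}(-x)\,dx=J(t)+J(-t), \tag{7}
$$

and for every interval $I$ of length $\sigma$,

$$
\int_I J(t)\,dt\le18\sigma^3 . \tag{8}
$$

Without noise and at $t=0$, (6) is the equation that Bandyopadhyay (2011) studied in order to verify the bivariate uniqueness criterion of Aldous and Bandyopadhyay (2005). Integral identities for cavity equations also appear in the work of Wästlund (2012) on minimum matching. The new ingredient here is the identity (7), with the noise term and for all $t$.

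### 2.4 Determining the Scale

If $Z$ has size $h$ and $|t|\le h$, one expects the left side of (7) to have order $h^2$. Its integral over $|t|\le h$ then has order $h^3$, which explains (2). The next two propositions make this precise.

**Proposition 3.** We have $E|Z|\le c_1\sigma$.

**Proposition 4.** Consider any sequence of laws for $(C,\tilde C)$ that satisfy the tail condition and have $\sigma\to0$. There is a subsequence along which the following statements hold.

I. The measures $\sigma^{-2}\theta(\sigma v)\,dv$ converge vaguely to a nonzero measure $m$, and $Z/\sigma$ converges in distribution to a symmetric integrable variable $\zeta$.

II. Put $y(\tau)=\tfrac12E|\zeta-\tau|$. Let $S$ be a sum of two independent logistic variables, independent of $\zeta$. For every even continuous function $\phi$ with compact support,

$$
\int\phi(\tau)\Big(y(\tau)^2-\frac{\tau^2}4\Big)d\tau=6\,E\Big[S_+^2\int\phi(Sv-\zeta)\,m(dv)\Big]. \tag{9}
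$$

III. The fraction of reassigned rows satisfies

$$
\frac\delta\sigma\longrightarrow\frac12\int\Big(\frac14-y'(\tau)^2\Big)d\tau\in(0,\infty). \tag{10}
$$

These propositions give the general rate.

**Theorem 1.** There are absolute constants $c_2,c_3>0$ such that, for every pair $(C,\tilde C)$ satisfying the tail condition with $\theta_0>0$,

$$
c_2\,\sigma\le\delta\le c_3\,\sigma .
$$

## 3 Sharp Constants for Resampling and Measurement Error

In the two basic noise models, (9) has a unique solution, so Proposition 4 gives exact asymptotics. Throughout this section, $C$ has any continuous distribution on $(0,\infty)$ with $P(C\le x)\sim x$. The uniform and exponential distributions are examples.

### 3.1 Resampled Costs

**Theorem 2.** Let $\tilde C$ be obtained by independently resampling each cost with probability $\varepsilon$. As $\varepsilon\to0$,

$$
\delta=(1+o(1))\,\pi\sqrt{\frac{3\varepsilon}8},
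$$

and $Z/\sqrt\varepsilon$ converges in distribution to the law with density $12(24+\tau^2)^{-3/2}$.

The limit is a scaled Student distribution with two degrees of freedom.

Theorem 2 also determines how well the optimum can be approximated using interactions of bounded order. Let $\Pi_n$ be the permutation matrix of $M$. Say that a random matrix has degree at most $d$ if it is a sum of square integrable random matrices, each a function of at most $d$ of the costs.

**Corollary 1.** For each $d$, the limit

$$
e_d=\lim_{n\to\infty}\ \min_{\deg\hat\Pi\le d}\ \frac1n\,E\|\Pi_n-\hat\Pi\|_F^2
$$

exists, and $e_d\sim\sqrt{3\pi/(8d)}$ as $d\to\infty$.

### 3.2 Measurement Error

**Theorem 3.** The boundary value problem

$$
u''(z)=u(z)^2-\frac{z^2}4,\qquad u(z)\ge\frac{|z|}2,\qquad \lim_{|z|\to\infty}\Big(u(z)-\frac{|z|}2\Big)=0 \tag{11}
$$

has a unique solution, and $\gamma=\frac12\int(\frac14-u'(z)^2)\,dz$ is positive and finite.

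Let $\tilde C=Ce^{s\eta}$, where $\eta$ is independent of $C$, has mean zero and variance one, and satisfies $Ee^{\lambda|\eta|}<\infty$ for some $\lambda>0$. As $s\downarrow0$,

$$
\delta=(1+o(1))\,\gamma\,(\pi s)^{2/3}.
$$

The constant depends on neither the law of $C$ nor the law of $\eta$. After a change of variables, (11) is the equation of Gálfi and Rácz (1988) for the front between two diffusing species that react with each other. Here the two species correspond to positive and negative displacements of the cavity field.

### 3.3 The Crossover

Theorem 1 also covers noise that is both rare and small. For $\varepsilon,s\in(0,1]$, let $\tilde C=Ce^V$ with $V$ independent of $C$. Let $V$ equal $s$ with probability $\varepsilon e^s/(1+e^s)$, equal $-s$ with probability $\varepsilon/(1+e^s)$, and vanish otherwise. Then $Ee^{-V}=1$ and $K(a,b)=E(a\wedge be^{-V})$, so

$$
\theta(v)=\varepsilon\,\frac{(e^s-e^{|v|})_+}{1+e^s}.
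$$

Equation (2) becomes $\sigma^3\asymp\varepsilon s\,(\sigma\wedge s)$. Hence, with absolute constants,

$$
\delta\asymp\min\big\{(\varepsilon s)^{1/2},\ (\varepsilon s^2)^{1/3}\big\}.
$$

The two regimes meet when the fraction of perturbed entries is comparable to the size of the perturbation.

## 4 Discussion

We have determined the order of the response of the optimal assignment to entrywise noise, and its leading constant for resampling and for measurement error. The variance of the noise does not determine the response. A small error in every entry moves the solution much more than a rare large error of the same variance.

All our statements let $n\to\infty$ first. They do not cover noise that decreases at a prescribed rate with $n$. We expect Theorem 2 to remain true whenever $\varepsilon\to0$ and $n\varepsilon\to\infty$, but we have not proved this.

It would also be useful to find analogues of (7) for cost densities that vanish or diverge at zero, and for the mean field traveling salesman problem. Their cavity fields are not logistic, and our proof does not apply to them as written.

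## A Appendix

### A.1 Proof of Lemma 1

**(i)** Since $\theta\le\theta_0\le1$, equation (2) gives $\sigma^2\le\theta_0\le1$.

The Lipschitz property of $K$ gives $\theta(v)\ge\theta_0-(e^{|v|}-1)$, which is at least $\theta_0-2|v|$ for $|v|\le1$. Hence $\theta\ge\theta_0/2$ on $[-\theta_0/4,\theta_0/4]$. By (2),

$$
2\sigma^3\ge\theta_0\min(\sigma,\theta_0/4).
$$

It follows that $\theta_0\le\max(2\sigma^2,\sqrt8\,\sigma^{3/2})\le3\sigma^{3/2}$.

**(ii)** Suppose that $a\le A$ and that $a$ and $a+w$ are both positive. Then $|\log((a+w)/a)|\ge\log(1+|w|/A)$. By unimodality,

$$
R(a,a+w)\le\psi(w):=A\,\theta\big(\operatorname{sgn}(w)\log(1+|w|/A)\big).
$$

The same bound is trivial if $a\wedge(a+w)\le0$.

The function $\psi$ is unimodal, so its integral over any interval of length $\sigma$ is at most its integral over $[-\sigma,\sigma]$. On that interval $|w|/A\le1$, so $\log(1+|w|/A)\ge|w|/(2A)$. Therefore

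$$
\int_{-\sigma}^\sigma\psi\le A\int_{-\sigma}^\sigma\theta\Big(\frac w{2A}\Big)dw\le2A^2\int_{-\sigma}^\sigma\theta=4A^2\sigma^3 .\qquad\blacksquare
$$

### A.2 Proof of Proposition 1

**Reduction to bounded costs.** Let $H$ be the distribution function of $C$. The matrix $H(C_{ij})$ has uniform entries. Its optimal cost tends to $\pi^2/6$ in probability (Aldous, 1992, 2001), and the largest entry of its optimal assignment tends to zero in probability (Frieze and Sorkin, 2007). Since $H(x)\sim x$, this assignment has $C$-cost less than 2 with probability tending to one.

Now apply to all entries a bounded, continuous, strictly increasing map that is the identity on $[0,2]$. With probability tending to one, this leaves $M$ unchanged. The same argument applies to $\tilde M$, and $K$ is unaffected. We may therefore assume that the costs are bounded.

**I.** Build a rooted tree in which the edges from each vertex to its children carry the points $(\xi_i,\tilde\xi_i)$ of an independent Poisson process with intensity $\nu$. The descendants of a vertex $v$ that are reached through edges with finite first weight form a PWIT. Let $X_v$ be the value of $\Phi$ on this PWIT. Define $\tilde X_v$ in the same way from the second weights.

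The pairs $(X_v,\tilde X_v)$ all have the same law. The pairs at the children of the root are independent of each other and of the weights on the root's edges. Thus (F1) gives (3).

**II.** Fix $L$ and $h$. Explore the bipartite graph from row 1 to depth $h$, using the edges with $n(C_{ij}\wedge\tilde C_{ij})\le L$. Each vertex has a binomial number of such edges, with mean at most $2L+o(1)$. With probability tending to one, the explored graph is therefore a tree. By the Poisson limit theorem it converges in distribution, with both weights, to the corresponding part of the doubly weighted tree in Part I.

Mark each edge by whether it belongs to $M$ and whether it belongs to $\tilde M$. The marks take finitely many values, so every subsequence has a further subsequence along which the marked graphs converge locally.

Take any such limit and keep only the first marks and the edges of finite first weight. By (F2), the root's edge in the first matching is the one minimizing $\xi_i-X_i$. By (F1), this edge is a function of the first weights, so it is identified almost surely in the joint limit as well. In the same way, the root's edge in the second matching minimizes $\tilde\xi_i-\tilde X_i$. The weights $nC_{1,M(1)}$ and $n\tilde C_{1,\tilde M(1)}$ are tight by (F2). Hence $P\{M(1)=\tilde M(1)\}$ converges to the probability that one child attains both minima.

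By the Mecke formula for Poisson processes and (3), this probability equals

$$
E\,\nu\{\xi<X_1+X_2,\ \tilde\xi<\tilde X_1+\tilde X_2\}=EK(S,\tilde S).
$$

The rows are exchangeable, so the first equality in (4) follows. The second follows from $ES_+=1$ and the definition of $R$. $\blacksquare$

### A.3 Proof of Proposition 2

Put $a=x-t/2+X$ and $b=x+t/2+\tilde X$. Then

$$
R(a,b)\le\theta_0\Big(\frac{a+b}2\Big)_+\le\frac{\theta_0}2\big\{(x+X)_++(x+\tilde X)_+\big\},
$$

so $0\le r_t(x)\le\theta_0\Lambda(x)$.

**Proof of (6).** By (3) and the formula for Poisson void probabilities,

$$
-\log g_t(x)=E\,\nu\{\xi\le a\text{ or }\tilde\xi\le b\}=E\{b_++(a_+-b_+)_++R(a,b)\}.
$$

Here $Eb_+=\Lambda(x+t/2)$, and

$$
E(a_+-b_+)_+=\int_0^\infty P(a>w\ge b)\,dw=\int_{-x}^\infty p_t .
$$

Thus

$$
g_t(x)=\bar F(x+t/2)\exp\Big(-\int_{-x}^\infty p_t-r_t(x)\Big), \tag{12}
$$

which is the first equation in (6).

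Exchanging the two problems interchanges $p_t$ and $q_t$. It replaces $g_t$, $r_t$ and $J(t)$ by $g_{-t}$, $r_{-t}$ and $J(-t)$. This gives the second equation.

**Proof of (7).** The functions $g_t$ and $r_t$ are Lipschitz. Write $F_t(x)=F(x+t/2)$. Differentiating (12) gives, almost everywhere,

$$
-g_t'(x)=g_t(x)\{F_t(x)+p_t(-x)+r_t'(x)\}.
$$

Integrate over $[-L,L]$ and let $L\to\infty$. The left side gives 1. On the right side, the first term gives

$$
\int g_tF_t=1-\int q_tF_t .
$$

Since $g_t(-x)=F_t(x)-p_{-t}(-x)$, the second term gives

$$
\int g_t(-x)\,p_t(x)\,dx=\int p_tF_t-\int p_t(x)\,p_{-t}(-x)\,dx .
$$

The product $g_tr_t$ vanishes at both ends of the line, so integration by parts shows that the third term gives $J(t)$. Consequently,

$$
\int p_t(x)\,p_{-t}(-x)\,dx=\int(p_t-q_t)F_t+J(t).
$$

Exchanging the two problems yields

$$
\int q_t(x)\,q_{-t}(-x)\,dx=\int(q_t-p_t)F_t+J(-t).
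$$

The sum of these two equations is (7).

**Proof of (8).** Take two independent copies $(X_i,\tilde X_i)$, and put $Z_i=\tilde X_i-X_i$. Then

$$
J(t)=E\,R\big(a(t),\,a(t)+Z_2+t\big),\qquad a(t)=\min(X_1,\tilde X_1-t)+X_2 . \tag{13}
$$

Since $a(t)\le S$, Lemma 1(ii) applies with $A=\max(1,S)$. Finally, $4EA^2\le4(1+\pi^2/3)<18$. $\blacksquare$

### A.4 Proof of Proposition 3

Let $B(t)=\int(p_t+q_t)$. We first show that, for $|t|\le1$,

$$
\max\{p_t(x),q_t(x)\}\le5\,\{B(t)+\theta_0\}\,(1+|x|)\,e^{-|x|}. \tag{14}
$$

By (6),

$$
q_t(x)\le\bar F(x+t/2)\Big\{\int_{-x}^\infty p_t+\theta_0\Lambda(x)\Big\},
$$

and the same inequality holds with $p_t$ and $q_t$ interchanged. For $x\ge0$, use $\bar F(x+t/2)\le2e^{-x}$ and $\Lambda(x)\le1+x$. This gives (14) with 2 in place of 5. For $x<0$, insert that bound in the integral and use $\Lambda(x)\le e^x$. This proves (14).

For $t\ge0$, (5) gives $B(t)=E(|Z|-t)_+$. In particular, $B(t)\le2E|X|<3$ and $E|Z|\le B(\sigma)+\sigma$. If $B(\sigma)\le\theta_0$, Lemma 1(i) finishes the proof. Assume therefore that $B(\sigma)>\theta_0$.

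Fix $t\in[0,\sigma]$ and write $B=B(t)$. Then $B>\theta_0$. By (14), there is an absolute constant $L\ge1$ such that $\int_{-L}^L(p_t+q_t)\ge B/2$. Suppose that $\int_{-L}^Lq_t\ge B/4$; the other case is symmetric.

For $x\in[L,L+1]$, the second equation in (6) gives

$$
p_t(x)\ge\bar F(L+2)\,(1-e^{-B/4})\ge c_4B .
$$

For $|x|\le L$, the first equation then gives

$$
q_t(x)\ge\bar F(L+1)\,(1-e^{-c_4B})\ge c_5B .
$$

Since $t\ge0$, we have $q_{-t}\ge q_t$. Hence (7) implies

$$
J(t)+J(-t)\ge c_5^2\,B(t)^2\ge c_5^2\,B(\sigma)^2 .
$$

Integrating over $[0,\sigma]$ and using (8), we obtain $c_5^2\,\sigma B(\sigma)^2\le36\sigma^3$. Thus $B(\sigma)\le6\sigma/c_5$. $\blacksquare$

### A.5 Proof of Proposition 4

We suppress the index of the sequence. Put $\hat Z=Z/\sigma$ and $m_\sigma(v)=\sigma^{-2}\theta(\sigma v)$.

By (2) and unimodality, $m_\sigma$ has mass 2 on $[-1,1]$ and mass at most $2T$ on $[-T,T]$ for $T\ge1$. By Proposition 3, $E|\hat Z|\le c_1$. We may therefore pass to a subsequence along which:

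- $m_\sigma(v)\,dv$ converges vaguely to a measure $m$ with $m([-1,1])\ge2$;
- $(X,\hat Z)$ converges in distribution to a pair $(X^*,\zeta)$;
- the 1-Lipschitz functions $\tau\mapsto E(\pm\hat Z-\tau)_+$ converge to functions $\beta_\pm(\tau)$.

**Step 1: the shape of $p_t$ and $q_t$.** Fix $\tau$ and let $t=\sigma\tau$. We have $B(t)\le E|Z|+2|t|$. By (14), the functions $p_t/\sigma$ and $q_t/\sigma$ are eventually bounded by a constant times $(1+|x|)e^{-|x|}$. The constant is uniform for $\tau$ in compact sets.

Their integrals over $(-x,\infty)$ are therefore bounded and uniformly Lipschitz in $x$. Every subsequence has a further subsequence along which these integrals converge pointwise. Moreover, $r_{\pm t}(x)/\sigma\le\theta_0\Lambda(x)/\sigma\to0$ by Lemma 1(i). By (6), $q_t/\sigma$ and $p_t/\sigma$ then converge pointwise to integrable functions $q$ and $p$. Dominated convergence gives

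$$
q=\mathcal Ap,\qquad p=\mathcal Aq,\qquad\text{where }\ \mathcal Ah(x)=\bar F(x)\int_{-x}^\infty h .
$$

Direct integration shows that

$$
\mathcal Af=f,\qquad \int F\,\mathcal Ah=\int Fh,\qquad \mathcal A^2h(x)=\bar F(x)\int\Lambda(x\wedge w)\,h(w)\,dw .
$$

Choose $\alpha$ so that $h=q-\alpha f$ satisfies $\int Fh=0$. Then $h=\mathcal A^2h$, so $|h|\le\mathcal A^2|h|$. The two sides of this inequality have the same integral against $F$, so they agree almost everywhere. The kernel of $\mathcal A^2$ is strictly positive, so $h$ has one sign almost everywhere. Hence $h=0$.

It follows that $q=p=\alpha f$. By (5), $\alpha=\beta_+(\tau)=\beta_-(\tau)$, and we call this common value $\beta(\tau)$. The limit does not depend on the further subsequence. We have proved that

$$
q_{\sigma\tau}/\sigma\to\beta(\tau)f,\qquad p_{\sigma\tau}/\sigma\to\beta(\tau)f, \tag{15}
$$

pointwise and with the domination above. By (7) and $\int f^2=1/6$,

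$$
\sigma^{-2}\{J(\sigma\tau)+J(-\sigma\tau)\}\to\tfrac13\,\beta(\tau)\beta(-\tau), \tag{16}
$$

and the convergence is bounded on compact sets of $\tau$.

**Step 2: uniform integrability.** The function $\beta$ is nonincreasing. Since $E\hat Z=0$, we have $\beta(-\tau)\ge\tau$. Integrate (16) over $[T,T+1]$ and use (8). This gives $\beta(T+1)\le108/T$ for all $T>0$.

Since $E(|\hat Z|-T)_+\to2\beta(T)$, the variables $\hat Z$ are uniformly integrable. Consequently,

$$
\beta(\tau)=E(\zeta-\tau)_+=E(-\zeta-\tau)_+\quad\text{for all }\tau .
$$

Thus $\zeta$ is integrable and symmetric, which proves Part I. Also $\beta(\tau)=y(\tau)-\tau/2$ and $y$ is even, so

$$
\beta(\tau)\beta(-\tau)=y(\tau)^2-\tau^2/4 . \tag{17}
$$

**Step 3: independence of $X^*$ and $\zeta$.** Let $\varphi$ be bounded and Lipschitz. Take $\tau_1<\tau_2$, and put

$$
\chi(z)=(z-\tau_1)_+-(z-\tau_2)_+ .
$$

Let $I_k=[X+\sigma\tau_k/2,\ \tilde X-\sigma\tau_k/2)$, understood as empty when the endpoints are in reverse order. Then

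$$
\int\varphi\,(q_{\sigma\tau_1}-q_{\sigma\tau_2})=E\int_{I_1\setminus I_2}\varphi .
$$

The set $I_1\setminus I_2$ has length $\sigma\chi(\hat Z)\le\sigma(\tau_2-\tau_1)$. It lies within distance $|Z|+\sigma|\tau_1|$ of $X$. The right side is therefore $\sigma E\{\varphi(X)\chi(\hat Z)\}+O(\sigma^2)$. Dividing by $\sigma$ and using (15), we obtain

$$
E\{\varphi(X^*)\chi(\zeta)\}=\{\beta(\tau_1)-\beta(\tau_2)\}\int\varphi f=E\varphi(X^*)\,E\chi(\zeta).
$$

Divide by $\tau_2-\tau_1$ and let $\tau_2\downarrow\tau_1$. This replaces $\chi$ by the indicator of $(\tau_1,\infty)$, so $X^*$ and $\zeta$ are independent.

**Step 4: the noise term.** By Skorokhod's representation theorem, we may assume that two independent copies $(X_i,\hat Z_i)$ converge almost surely to $(X_i^*,\zeta_i)$, for $i=1,2$. Put $S^*=X_1^*+X_2^*$.

Let $\phi\ge0$ be even and continuous with compact support. By (13), $\sigma^{-2}\int\phi(\tau)J(\sigma\tau)\,d\tau=E\Gamma$, where

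$$
\Gamma=\sigma^{-2}\int\phi(\tau)\,R\big(a(\sigma\tau),\ a(\sigma\tau)+\sigma(\hat Z_2+\tau)\big)\,d\tau .
$$

Both arguments of $R$ converge to $S^*$, uniformly on the support of $\phi$. If $S^*<0$, then $\Gamma$ is eventually zero.

Suppose that $S^*>0$, and choose $0<s_1<S^*<s_2$. By the mean value theorem, the logarithm of the ratio of the two arguments is $\sigma(\hat Z_2+\tau)$ divided by a number lying between them. By unimodality, we eventually have

$$
s_1\,m_\sigma\Big(\frac{\hat Z_2+\tau}{s_1}\Big)\le\sigma^{-2}R\le s_2\,m_\sigma\Big(\frac{\hat Z_2+\tau}{s_2}\Big)
$$

on the support of $\phi$, where $R$ is evaluated as in $\Gamma$. The integrals of these two bounds against $\phi$ are

$$
s_k^2\int\phi(s_kv-\hat Z_2)\,m_\sigma(v)\,dv,\qquad k=1,2.
$$

By vague convergence and the uniform continuity of $\phi$, they converge to $s_k^2\int\phi(s_kv-\zeta_2)\,m(dv)$. Letting $s_1$ and $s_2$ tend to $S^*$ gives

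$$
\Gamma\to(S^*_+)^2\int\phi(S^*v-\zeta_2)\,m(dv)\quad\text{almost surely}.
$$

By Lemma 1(ii), $\Gamma$ is at most $\max(1,S)^2$ times a constant depending only on $\phi$. This bound is integrable, and its law does not change along the sequence. Hence the expectations converge as well.

Combining this limit with (16), (17) and Step 3 proves (9) for $\phi\ge0$. Linearity then gives Part II.

**Step 5: the reassigned fraction.** In (4), we have $ER(S,\tilde S)\le\theta_0=o(\sigma)$. Also,

$$
\sigma^{-1}(S_+-\tilde S_+)_+\to\mathbf 1\{S^*>0\}\,(-\zeta_1-\zeta_2)_+\quad\text{almost surely}.
$$

The left side is at most $|\hat Z_1|+|\hat Z_2|$, which is uniformly integrable. Let $G$ be the distribution function of $\zeta$. By independence and symmetry,

$$
\frac\delta\sigma\to\frac12E(\zeta_1-\zeta_2)_+=\frac12\int G(1-G).
$$

Since $y'=G-1/2$ almost everywhere, this is the limit in (10). It is finite because $\zeta$ is integrable.

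The limit vanishes only if $\zeta=0$ almost surely. In that case the left side of (9) would vanish for every $\phi$. But $m\ne0$, so the right side is positive for a suitable $\phi\ge0$. This proves Part III. $\blacksquare$

### A.6 Proof of Theorem 1

By (4), Proposition 3 and Lemma 1(i),

$$
\delta\le2E|Z|+\theta_0\le(2c_1+3)\,\sigma .
$$

For the lower bound, note that for $a,b\ge0$,

$$
K(a,b)\le K(a,a)+(b-a)_+=(1-\theta_0)\,a+(b-a)_+ .
$$

Since $ES_+=E\tilde S_+$, (4) gives $E(\tilde S_+-S_+)_+=E(S_+-\tilde S_+)_+\le\delta$. Therefore $1-\delta\le1-\theta_0+\delta$, and so

$$
\delta\ge\theta_0/2\ge\sigma^2/2 .
$$

If the lower bound in the theorem failed, there would be a sequence of laws with $\delta/\sigma\to0$. The last inequality would force $\sigma\to0$, and this contradicts (10). $\blacksquare$

### A.7 Proof of Theorem 2

Here $K(a,b)=(1-\varepsilon)(a\wedge b)$, so $\theta\equiv\varepsilon$ and $\sigma=\sqrt\varepsilon$. The measure $m$ in Proposition 4 is Lebesgue measure. The right side of (9) is then $6\,ES_+\int\phi=6\int\phi$. Since $y$ is even, continuous and nonnegative,

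$$
y(\tau)=\sqrt{6+\tau^2/4}.
$$

The limit is thus the same along every subsequence. The density of $\zeta$ is $y''(\tau)=12(24+\tau^2)^{-3/2}$, and (10) gives

$$
\frac\delta{\sqrt\varepsilon}\to\frac12\int\frac{6}{24+\tau^2}\,d\tau=\pi\sqrt{\frac38}.\qquad\blacksquare
$$

### A.8 Proof of Corollary 1

Let $\Pi_n=\sum_U\Pi_{n,U}$ be the Efron–Stein decomposition, indexed by sets $U$ of entries (O'Donnell, 2014, Chapter 8). Put

$$
w_{n,k}=\frac1n\sum_{|U|=k}E\|\Pi_{n,U}\|_F^2 .
$$

These weights sum to one. By orthogonality, the minimum in the corollary equals $\sum_{k>d}w_{n,k}$. Under resampling with probability $\varepsilon$,

$$
\sum_kw_{n,k}(1-\varepsilon)^k=\frac1nE\langle\Pi_n,\tilde\Pi_n\rangle\to1-\delta(\varepsilon),\qquad0<\varepsilon\le1 .
$$

By the continuity theorem for generating functions, each $w_{n,k}$ converges to a limit $w_k$. These limits sum to one because $\delta(\varepsilon)\to0$. Hence $e_d=\sum_{k>d}w_k$ exists. By Theorem 2, as $z\uparrow1$,

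$$
\sum_{d\ge0}e_dz^d=\frac{\delta(1-z)}{1-z}\sim\pi\sqrt{\frac38}\,(1-z)^{-1/2}.
$$

The sequence $e_d$ is monotone. The Tauberian theorem for power series (Feller, 1971, Section XIII.5) now gives

$$
e_d\sim\frac{\pi\sqrt{3/8}}{\Gamma(1/2)}\,d^{-1/2}=\sqrt{\frac{3\pi}{8d}}.\qquad\blacksquare
$$

### A.9 Proof of Theorem 3

**The noise profile.** For small $s$, multiply $\tilde C$ by the constant $Ee^{-s\eta}=1+O(s^2)$. We may then write $\tilde C=Ce^V$, where $V=s\eta+\log Ee^{-s\eta}$ and $Ee^{-V}=1$.

The ratio $P(C\le x)/x$ is bounded on $(0,\infty)$. Dominated convergence therefore verifies the tail condition, with $K(a,b)=E(a\wedge be^{-V})$. Thus

$$
\theta(v)=E(1-e^{v-V})_+\quad(v\ge0),\qquad \theta(v)=E(e^{-V}-e^{-v})_+\quad(v\le0).
$$

Integrating in $v$ gives

$$
\int\theta=E\big[V-1+e^{-V};\,V>0\big]+E\big[1-(1+V)e^{-V};\,V<0\big],
$$

and, for every $h\ge0$,

$$
\int_{|v|>h}\theta\le E\big[V^2e^{|V|};\,|V|>h\big].
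$$

Both expressions inside the expectations in the first formula are asymptotic to $V^2/2$ as $V\to0$. Since $V/s\to\eta$, the exponential moment assumption and dominated convergence give $\int\theta\sim s^2/2$. They also give $\int_{|v|>h}\theta=o(s^2)$ whenever $h/s\to\infty$.

Take $h$ to be any fixed multiple of $s^{2/3}$. Comparing the two sides of (2) at $h$ shows that $\sigma^3\sim s^2/4$. It also follows that the limit $m$ in Proposition 4 is a point mass of size 2 at the origin.

**The limit equation.** The right side of (9) is now $12\,ES_+^2\,E\phi(\zeta)=4\pi^2E\phi(\zeta)$. By symmetry, $\zeta$ has the continuous density $(y^2-\tau^2/4)/(4\pi^2)$. Equivalently,

$$
4\pi^2y''=y^2-\tau^2/4 .
$$

Moreover, $y(\tau)-|\tau|/2=E(\zeta-|\tau|)_+$ is nonnegative and tends to zero at infinity. With $\ell=(4\pi^2)^{1/3}$, the function $u(z)=y(\ell z)/\ell$ therefore solves (11). This proves existence.

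If $u_1$ and $u_2$ both solve (11), their difference $D$ satisfies $D''=(u_1+u_2)D$. Hence

$$
(D^2)''=2D'^2+2(u_1+u_2)D^2\ge0 .
$$

A nonnegative convex function that vanishes at both ends of the line is zero. This proves uniqueness.

The limit in (10) is thus $\ell\gamma$ along every subsequence. In particular, $0<\gamma<\infty$. Finally, $\ell\sigma\sim(\pi s)^{2/3}$, which gives the stated asymptotic formula. $\blacksquare$
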